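\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vb}{\bar v}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\begin{document}

\title{A local CLT for self-repelling random walks at arbitrary coupling, with logarithmic corrections in the marginal case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a local central limit theorem and an invariance principle for Gaussian random walks whose points repel each other through a superharmonic potential, without a small parameter. For the potential $\lambda|x|^{-\alpha}$ with $4<\alpha\le d-2$, the walk is diffusive for every $\lambda>0$. In the marginal case $\alpha=4$, $d\ge8$, the limit is Gaussian for every $\lambda>0$, and the variance is asymptotic to an explicit multiple of $n\sqrt{\lambda\log n}$. For small $\lambda$ this also holds for the Coulomb chain in its critical dimension six.
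\end{abstract}

\section{Introduction}

\subsection{On self-repelling walks}

Denote by $\phi_t$ the centered normal density on $\R^d$ with covariance $t$ times the identity, and by $G$ a vector with density $\phi_1$. For a pair potential $v\ge0$, consider the probability measure
\begin{equation}\label{model}
dP_n=\frac1{Z_n}\exp\Big(-\sum_{0\le i<j\le n}v(X_j-X_i)\Big)\prod_{i=1}^n\phi_1(\xi_i)\,d\xi_i,
\qquad X_j=\xi_1+\dots+\xi_j .
\end{equation}
We write $E_n$ for the expectation and $p_n$ for the density of $X_n$. The partition functions are submultiplicative, so $\mu=\lim Z_n^{1/n}$ exists.

The choice $v=\beta 1_{\{|x|\le\rho\}}$ gives the weakly self-avoiding walk for which Avena, Bolthausen and Ritzmann \cite{ABR} proved a local CLT when $d\ge5$ and $\beta$ is small. The strength of the repulsion is believed to be immaterial. In high dimensions, every repulsion with fast enough decay should give diffusive behavior, and at the borderline there should be universal logarithmic corrections. For spin systems, results at all couplings start from the infrared bound. No such bound has been available for \eqref{model}.

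We prove a bound of this type, and both predictions, for superharmonic potentials. \emph{Throughout, $d\ge3$ and $v$ is positive, rotationally invariant, superharmonic on $\R^d$, and tends to $0$ at infinity.} We write $v(r)$ for its value at distance $r$. Examples are $\lambda|x|^{-\alpha}$ with $0<\alpha\le d-2$, and $\beta\min(1,(\rho/|x|)^{d-2})$, the smallest superharmonic majorant of the potential in \cite{ABR}.

\subsection{Main results on superharmonic potentials}

\begin{theorem}[Gaussian domination]\label{ThDom}
For all $0\le i<j\le n$ and $x\in\R^d$, the variable $|X_j-X_i-x|$ is stochastically larger under $P_n$ than $\sqrt{j-i}\,|G|$. Moreover $p_n\le(2\pi n)^{-d/2}$ and $E_n|X_n|^2\ge dn$.
\end{theorem}

The limit theorem requires some decay of $v$. The constant $\lambda_0(d)\in(0,1)$ below is fixed in the proof.

\begin{condition}[Decay of the potential]\label{Cond}
One of the following holds.
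\begin{enumerate}
\item[V1] $\limsup_{r\to\infty}r^4v(r)\le\lambda_0(d)$.
\item[V2] $d\ge8$ and $v(x)=\lambda(a^2+|x|^2)^{-2}$, with arbitrary $\lambda>0$ and $a\ge0$.
\end{enumerate}
\end{condition}

Put $\mathcal V(n)=\int_1^{\sqrt n}r^3v(r)\,dr$. As $v$ is decreasing, $\mathcal V(\infty)<\infty$ implies $r^4v(r)\to0$. In that case V1 holds however strong the potential is.

\begin{theorem}[Local CLT]\label{ThMain}
Under Condition \ref{Cond} there are numbers $\delta_n\ge1$ with the following properties as $n\to\infty$.
\begin{enumerate}
\item[a)] $\|p_n-\phi_{n\delta_n}\|_1\to0$, and $p_n(x)\le\phi_{n\delta_n}(x)+o\big((n\delta_n)^{-d/2}\big)$ uniformly in $x$.
\item[b)] The linear interpolation of $(X_{nt}/\sqrt{n\delta_n})_{0\le t\le1}$ converges in law to standard Brownian motion, and $E_n|X_n|^2\sim dn\delta_n$.
\item[c)] If $\mathcal V(\infty)<\infty$, then $\delta_n$ and $Z_n\mu^{-n}$ converge to limits in $[1,\infty)$.
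\item[d)] If $\mathcal V(\infty)=\infty$, then
\[
\delta_n^2\sim\frac{16\,\mathcal V(n)}{d(d-2)(d-4)},\qquad Z_n=\mu^n\delta_n^{d/4+o(1)} .
\]
\end{enumerate}
\end{theorem}

\subsection{Riesz and Coulomb potentials}

The next statement is a special case of Theorem \ref{ThMain}.

\begin{theorem}\label{ThRiesz}
Let $v(x)=\lambda|x|^{-\alpha}$. The local CLT and the invariance principle hold in the following cases.
\begin{enumerate}
\item[a)] $4<\alpha\le d-2$ and $\lambda>0$ is arbitrary. Then $E_n|X_n|^2\sim d\delta n$ and $Z_n\sim A\mu^n$ for some $\delta,A\ge1$. This covers the Coulomb potential for all $d\ge7$.
\item[b)] $\alpha=4$, $d\ge8$ and $\lambda>0$ is arbitrary; or $\alpha=4$, $d\in\{6,7\}$ and $\lambda\le\lambda_0(d)$. Then
\[
E_n|X_n|^2\sim n\sqrt{\frac{8d\lambda\log n}{(d-2)(d-4)}},\qquad Z_n=\mu^n(\log n)^{d/8+o(1)} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
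\item[a)] For the weakly charged Coulomb chain in $d=6$ we get $E_n|X_n|^2\sim n\sqrt{6\lambda\log n}$.
\item[b)] Superharmonic potentials decay at best like $|x|^{2-d}$. We therefore do not settle the strong coupling problem for potentials of finite range. We also do not reach large $\lambda$ for $\alpha=4$ in $d=6,7$.
\item[c)] In contrast to \cite{ABR}, we give no error rates, and the pointwise estimate is one-sided. As observed there, a uniform two-sided estimate cannot be expected, because the two ends of the walk interact when $|x|$ is of order one.
\end{enumerate}
\end{remark}

\subsection{Related literature and structure of the paper}

Diffusive behavior of self-avoiding walks was established with the lace expansion by Brydges and Spencer \cite{BrSp} at weak coupling, and by Hara and Slade \cite{HaSl} for the nearest-neighbor strict model, where a numerically small bubble diagram is used. The approach of Duminil-Copin, Markar, Panis and Slade \cite{DMPS} avoids the expansion but also uses a small parameter. Logarithmic corrections for the four-dimensional weakly self-avoiding walk were obtained at weak coupling by Bauerschmidt, Brydges and Slade \cite{BBS}. Non-perturbative results in a marginal case exist for other models: Gaussianity for four-dimensional Ising and $\varphi^4$ models, by Aizenman and Duminil-Copin \cite{ADC}, and Hutchcroft's work on long-range percolation, surveyed in \cite{Hu}.

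The critical dimension six of the Coulomb chain goes back to Pfeuty, Velasco and de Gennes \cite{PVG}. The threshold $\alpha=4$, with logarithmic corrections, is predicted by Bouchaud, M\'ezard, Parisi and Yedidia \cite{BMPY}. Rigorous work on such models includes the bounds of Li and Mueller \cite{LM} for the three-dimensional Coulomb chain, and the anti-confinement estimates of Schmidt and Sellke \cite{SS} for other self-repelling walks. We know of no earlier published proof of a Gaussian limit for these chains.

Several of our tools have antecedents. Spherical averaging of a superharmonic energy is used for Coulomb gases, in particular by Thoma \cite{Th}; we apply it to a drift of the walk instead of the position of a particle. Theorem \ref{ThDom} plays the role that the bound of Fr\"ohlich, Simon and Spencer \cite{FSS} plays for spin systems. Induction on a memory cutoff goes back to \cite{BrSp}. Our use of rotations is in the spirit of Mermin and Wagner \cite{MW}.

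Section \ref{SecProof} proves Theorem \ref{ThDom} and derives Theorem \ref{ThMain} from Lemma \ref{LeKey}, which says that the interaction is weak on large scales. Under V1 this lemma follows at once from Gaussian domination. Section \ref{SecKey} proves it under V2.

\section{Proof of the local CLT}\label{SecProof}

Put $\vb(t)=v(\sqrt t)$ and $F(t)=\int v\phi_t$. Since $v(r)$ is a concave function of $r^{2-d}$,
\begin{equation}\label{reg}
\vb(t)\le\vb(\varepsilon t)\le\varepsilon^{1-d/2}\vb(t),\qquad0<\varepsilon\le1 .
\end{equation}
In particular, Condition \ref{Cond} forces $d\ge6$. Let $q=(2d-3)/(2d-4)$, so that $q(d-2)<d-1$ and $1/q+1/(2d)<1$. By \eqref{reg}, for a random vector $Y$,
\begin{equation}\label{ballv}
P(|Y|\le r)\le K(r^2/t)^{(d-1)/2}\ \ \forall r>0\quad\Longrightarrow\quad\|v(Y)\|_q\le L(K)\,\vb(t).
\end{equation}
It follows that $F\asymp\vb$ and $|tF'(t)|\le LF(t)$.

Let $\bar\lambda=1$ under V1 and $\bar\lambda=\lambda$ under V2, so that $t^2\vb(t)\le\bar\lambda$ for large $t$. The letters $L,c$ denote positive constants that depend only on $d$ and $\bar\lambda$, and on any displayed arguments. The parameter $\gamma>0$ will be taken small, depending only on $d$ and $\bar\lambda$. What counts as a ``large'' length may also depend on $v$ and $\gamma$.

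\subsection{Gaussian domination and cuts}

For a finite interval $J\subset\Z$ let $X_J=\sum_{i\in J}\xi_i$. A \emph{weight} $w$ assigns a number $w_J\in[0,1]$ to each $J$. It has \emph{range} $\ell$ if $w_J=0$ for $|J|>\ell$. Given a finite interval $W$ and a boundary condition $(\xi_i)_{i\notin W}$, put
\[
H=\sum_{J\cap W\ne\emptyset}w_Jv(X_J).
\]
Boundary values may be $\infty$, in which case the terms containing them are zero. The boundary condition is \emph{free} if both neighbors of $W$ have the value $\infty$.

A \emph{$w$-measure on $W$} is the normalization of $e^{-H}\prod_{i\in W}\phi_1(\xi_i)d\xi_i$, or a mixture of such measures over boundary conditions. It is also a $w$-measure on each subinterval of $W$. For real $\tau\ge1$, a \emph{$\tau$-measure} is a $w$-measure with
\[
w_J=\min\big(1,(\tau+1-|J|)_+\big).
\]
This weight has range $T=\lceil\tau\rceil$. The measure $P_n$ is the $n$-measure on $[1,n]$ with free boundary condition.

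\begin{lemma}\label{LeDom}
Let $Q$ be a $w$-measure on $W$, let $X_J$ be finite, and let $k=|J\cap W|\ge1$. For every $x$, $|X_J-x|$ is stochastically larger than $\sqrt k|G|$. The density $f$ of $X_J$ satisfies
\begin{equation}\label{mean}
f\le(1+t/k)^{d/2}\,f*\phi_t,\qquad t>0 .
\end{equation}
In particular $Q[v(X_J)]\le F(k)$ and $\|v(X_J)\|_q\le L\vb(k)$.
\end{lemma}

\begin{proof}
Both claims are preserved by mixtures and translations. So we fix the boundary condition and assume $J\subset W$. Write $\xi_i=\xi_i'+X_J/k$ for $i\in J$, and condition on the $\xi'_i$ and on all increments outside $J$. The conditional density of $X_J$ is proportional to $\phi_k(y)e^{-V(y)}$, where
\[
V(y)=\sum_{I\cap J\ne\emptyset}w_I\,v\Big(z_I+\frac{|I\cap J|}k\,y\Big)
\]
for some fixed vectors $z_I$. This function is superharmonic.

For any $x$ the conditional density can therefore be written as $\phi_k(y-x)h(y)$, where $\log h$, and hence $h$, is subharmonic. The spherical means of $h$ around $x$ increase with the radius. This gives the stochastic domination. They are also at least $h(x)$. So the convolution with $\phi_t$, evaluated at $x$, is at least $h(x)(2\pi(k+t))^{-d/2}$, which is \eqref{mean}.
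\end{proof}

Theorem \ref{ThDom} follows, letting $t\to\infty$ in \eqref{mean} for the density bound.

Suppose we lower a weight from $w$ to $w'$. Let $V=\sum_{J\cap W\neq\emptyset}(w_J-w'_J)v(X_J)$, and let $Q,Q'$ be the two measures, with the same boundary condition and with partition functions $Z,Z'$. Jensen's inequality gives
\begin{equation}\label{remove}
e^{-Q'[V]}\le Z/Z'\le1,\qquad Q\le e^{Q'[V]}Q' .
\end{equation}
We call $Q'[V]$ the \emph{cost}. For mixtures we bound the cost separately for each boundary condition.

To \emph{cut at $(U,m)$} means to set $w_J=0$ for all $J$ that meet $U$ and have $|J|>m$. If $w_J=1$ for $|J|\le m$, the result is an $m$-measure on $U$. The following lemma shows that cuts are cheap.

\begin{lemma}\label{LeKey}
Let $\gamma>0$. Assume V2, or V1 with $\lambda_0\le c\gamma$. Then there is $k_0$ with the following property. Let $Q$ be a $w$-measure on $W$, with $w$ of range $\ell$. Let $I\subset W$ be an interval such that
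\begin{enumerate}
\item[i)] $|I|\ge\max(k_0,\log^2\ell)$, and $w_J=1$ for all $J\subset I$ with $|J|\le k_0$;
\item[ii)] the boundary condition is free, or $\dist(I,W^c)\ge\ell/80$.
\end{enumerate}
Then $\|v(X_J)\|_q\le\gamma|I|^{-2}$ for every interval $J\supset I$.
\end{lemma}

Under V1 this is immediate from Lemma \ref{LeDom}. For V2 see Section \ref{SecKey}.

Now suppose that $w_J=1$ for $|J|\le m$, where $m$ is large and $m\ge\log^3\ell$. Suppose also that the boundary condition is free or $\dist(U,W^c)\ge\ell/40$. Every nonzero term removed by the cut at $(U,m)$ belongs to an interval $J$ that contains an $I$ as in the lemma, with $|I|\ge|J|/100$. Hence
\begin{equation}\label{cut}
Q'[v(X_J)]\le L\gamma|J|^{-2},\qquad\text{cost}\le L\gamma\big(|U|/m+\log(\ell/m)\big).
\end{equation}

\subsection{Mixing at finite memory}

\begin{proposition}\label{PrMix}
For large $\tau$ there is a probability measure $\Pi_\tau$ on $(\R^d)^{\Z}$, invariant under shifts and under $O(d)$, which is a $\tau$-measure on every finite interval. If $Q$ is a $\tau$-measure on $W$, and $I\subset W$ is an interval with $N=\dist(I,W^c)\ge9T$, then the laws of $(\xi_i)_{i\in I}$ satisfy
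\begin{equation}\label{mix}
\big|\log(dQ/d\Pi_\tau)\big|\le\min(2,Le^{-cN/\tau}).
\end{equation}
\end{proposition}

\begin{proof}
For a positive kernel $K$ let
\[
\kappa(K)=\sup\log\frac{K(x,y)K(x',y')}{K(x,y')K(x',y)} .
\]
This does not increase when $K$ is composed, on either side, with a positive kernel. By the Birkhoff--Hopf theorem \cite{Bi}, $\tanh(\kappa(K)/4)$ is the contraction coefficient of $K$ in Hilbert's projective metric, and so it is submultiplicative.

Let $\kappa(\tau,N)$ be this quantity for the partition function of the $\tau$-measure on $[1,N]$, regarded as a kernel in the left and right boundary conditions. It is non-increasing in $N$. Two windows of length at least $T$ that are separated by $T$ sites interact only through those sites. So the kernel of the combined window is a composition, and for $N\ge T$
\begin{equation}\label{birk}
\kappa(\tau,2N+T)\le2\log\cosh\big(\kappa(\tau,N)/2\big)\le\max\big(\kappa(\tau,N),1\big)-\tfrac34 .
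\end{equation}

Take $W=[1,8T]$, let $U$ consist of its central $6T$ sites, and cut at $(U,m)$ with $m=\lceil T/4\rceil$. The new kernel is the memory-$m$ kernel of $U$, composed with positive kernels on both sides. For large $\tau$ we have $6T\ge17m$. So \eqref{remove}, \eqref{cut} and \eqref{birk} give, for small $\gamma$,
\[
\kappa(\tau,8T)\le\kappa(m,6T)+L\gamma\le\max\big(\kappa(m,8m),1\big)-\tfrac14 .
\]
Cutting at $(U,0)$ instead, and using Lemma \ref{LeDom}, shows that $\kappa(\tau,8T)$ is bounded for bounded $\tau$. Therefore $\kappa(\tau,8T)\le1$ for all large $\tau$. By submultiplicativity, $\kappa(\tau,N)\le Le^{-cN/\tau}$ for $N\ge8T$.

Consider an interval of length at least $T$ with $N\ge8T$ sites of $W$ on each side. A change of the boundary condition changes the density of its increments by a factor between $e^{-2\kappa(\tau,N)}$ and $e^{2\kappa(\tau,N)}$. So the $\tau$-measures have a unique limit as $W\uparrow\Z$, and this limit has the stated properties.
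\end{proof}

\subsection{On the diffusion constants}

Write $X_t=X_{[1,t]}$, and define, with norms taken under $\Pi_\tau$,
\[
u(\tau)=\tau^{-1}\max_{t\le T}\|X_t\|_{4d}^2,\qquad
\delta(\tau)=\lim_{t\to\infty}\frac{\Pi_\tau|X_t|^2}{dt},\qquad
s(\tau)=\sqrt{\tau\delta(\tau)} .
\]
By \eqref{remove}, the law of finitely many increments is at most a constant times a Gaussian law. So $u$ is finite, and $\delta$ exists by \eqref{mix}. Lemma \ref{LeDom} gives $u,\delta\ge1$.

We record the usual consequences of \eqref{mix} for the centered block sums $Y_a=X_{(aT,(a+1)T]}$. For $r\le4d$, a joint cumulant of $r$ of their coordinates is at most $L(u\tau)^{r/2}e^{-cD}$ in absolute value, where $D$ is the largest gap between consecutive indices. The same holds for incomplete blocks. Summing gives $\big|\Pi_\tau|X_t|^2-d\delta t\big|\le Lu\tau$, and bounds the $r$-th cumulants of $X_t$ by $L(1+t/\tau)(u\tau)^{r/2}$. Odd cumulants vanish, and therefore
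\begin{equation}\label{mom}
\|X_t\|_{4d}^2\le L\big(\delta t+u\sqrt{\tau(t+\tau)}\big).
\end{equation}
Next, by H\"older's inequality and \eqref{mix},
\begin{equation}\label{three}
\big|\Cov(Y_a\cdot Y_b,v(Y_0))\big|\le Le^{-c(|a|+|b|)}u\tau\,\|v(Y_0)\|_q .
\end{equation}
Indeed, one of the indices $0,a,b$ is at distance at least $\max(|a|,|b|)/2$ from the other two, and the covariance would vanish if its block were independent of theirs.

For non-integer $\tau$, only the weights of intervals of length $T$ vary with $\tau$. We differentiate the expectation of $\xi_i\cdot\xi_j$ in finite volume, pass to the limit using \eqref{mix}, and sum over $j$. This shows that $\delta$ is continuous and that, for non-integer $\tau$,
\begin{equation}\label{der}
\delta'(\tau)=-\frac1d\sum_{a,b\in\Z}\Cov\big(Y_a\cdot Y_b,v(Y_0)\big).
\end{equation}

\begin{lemma}\label{LeMom}
For large $\tau$ we have $u(\tau)\le L\delta(\tau)$ and $|\delta'(\tau)|\le L\gamma\delta(\tau)/\tau$.
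\end{lemma}

\begin{proof}
By \eqref{three}, \eqref{der} and Lemma \ref{LeKey}, $|\delta'|\le L\gamma u/\tau$. So it suffices to prove the first bound.

Let $M\ge2$ be an integer with $\gamma M\le1$, and let $m\le\tau\le Mm$. Cut $\Pi_\tau$ at $([-9m,T+9m],m)$. By \eqref{cut} and \eqref{mix}, $\Pi_\tau\le L\Pi_m$ on $[1,T]$. So \eqref{mom} gives
\begin{align*}
u(\tau)&\le L_1\big(\delta(m)+u(m)\sqrt{m/\tau}\big),\\
|\delta(\tau)-\delta(m)|&\le L\gamma\log M\,\big(\delta(m)+u(m)\big),
\end{align*}
where $L_1\ge1$ does not depend on $M$. Fix $M\ge16L_1^2$ and follow the scales $m=m_0M^j$, with $m_0$ large.

If $u(m)>4L_1\delta(m)$, then $u(Mm)\le u(m)/2$. Since $u\ge1$, we must reach a scale with $u(m)\le4L_1\delta(m)$. At such a scale, for small $\gamma$, we have $\delta(\tau)\ge\delta(m)/2$ on $[m,Mm]$, and $u(Mm)\le2L_1\delta(m)\le4L_1\delta(Mm)$. The inequality thus persists along the scales. The two displayed bounds extend it, with another constant, to intermediate $\tau$.
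\end{proof}

Consequently $s$ is eventually increasing, and for large $m\le\tau$
\begin{equation}\label{slow}
(\tau/m)^{-L\gamma}\le\delta(\tau)/\delta(m)\le(\tau/m)^{L\gamma}.
\end{equation}
We also obtain a central limit theorem:
\begin{enumerate}
\item[(CLT)] \emph{Under $\Pi_m$, the finite-dimensional distributions of $(X_{\lfloor kt\rfloor}/\sqrt{k\delta(m)})_{t\ge0}$ converge to those of Brownian motion as $k/m\to\infty$, uniformly in large $m$, at a rate depending only on $d$ and $\bar\lambda$.}
\end{enumerate}
To see this, use blocks of length $m(k/m)^{1/2}$ separated by gaps of length $m(k/m)^{1/4}$. The gaps are negligible in $L^2$. The blocks are asymptotically independent in total variation by \eqref{mix}. They satisfy Lyapunov's condition by \eqref{mom} and Lemma \ref{LeMom}.

\subsection{Small ball estimates}

When $\delta$ is large, Lemma \ref{LeDom} underestimates the size of the walk. We now correct this.

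\begin{proposition}\label{PrBall}
Let $m$ be a large integer and $Q$ an $m$-measure on an interval $U$ of length $k$. Then
\begin{equation}\label{four}
\big|Q[e^{i\theta\cdot X_U}]\big|\le Le^{-ck\delta(m)|\theta|^2}\qquad\text{for }|\theta|\le c/s(m).
\end{equation}
If $k\ge m/10$, then $\|v(X_U)\|_q\le L\vb(k\delta(m))$.
\end{proposition}

\begin{proof}
Write $s=s(m)$ and $\delta=\delta(m)$.

\emph{The Fourier bound.} Let $I$ be an interval of length $Nm$. Under $\Pi_m$, let $X,X'$ be conditionally independent copies of $X_I$ given the increments outside $I$. By \eqref{mix} and Lemma \ref{LeMom}, their conditional mean has $L^2$ norm at most $Ls$. So $\theta\cdot(X-X')$ has second moment at least $2(N-L)s^2|\theta|^2$, and fourth moment at most $LN^2s^4|\theta|^4$. Fix $N$ large. Expanding the cosine gives
\[
\Pi_m\Big[\,\big|\Pi_m[e^{i\theta\cdot X_I}\mid\xi_j,\ j\notin I]\big|\,\Big]\le1-cs^2|\theta|^2,\qquad|\theta|\le c/s .
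\]

Let $I^+$ be $I$ enlarged by $10m$ sites on each side. Within distance $m$ of $I$, every $m$-measure on $I^+$ is at least $e^{-2}\Pi_m$, and it has the same conditional law in $I$. So for \emph{every} boundary condition, the characteristic function of $X_{I^+}$ has modulus at most $1-cs^2|\theta|^2$. Translates of $I^+$ separated by $m$ sites are conditionally independent given all other increments. Packing such translates into $U$ proves \eqref{four}. By Esseen's inequality, $Q(|X_U-x|\le r)\le Lr^d\int_{|\theta|\le c/r}|Q[e^{i\theta\cdot X_U}]|\,d\theta$, we get
\begin{equation}\label{ess}
Q(|X_U-x|\le r)\le L\big(r^2/(k\delta)\big)^{d/2},\qquad r\ge s .
\end{equation}

\emph{Smaller balls.} Let $e_m$ be the supremum of $|J|^2Q[v(X_J)]$ over all $J$ with $|J|>m$ and all $m$-measures on $J$. Lemma \ref{LeKey}, applied to the middle third of $J$, gives $e_m\le L\gamma$. Put
\[
B=\max\Big(1,\ \max_{\sqrt m\le m'<m}e_{m'}\delta(m')\Big).
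\]
We claim that for $k\ge m/10$, all $x$ and all $r>0$,
\begin{equation}\label{ballB}
Q(|X_U-x|\le r)\le L\big(Br^2/(k\delta)\big)^{(d-1)/2}.
\end{equation}
We may assume $K:=k\delta/r^2\ge1$. For $r\ge s$ the claim follows from \eqref{ess}.

Suppose $\sqrt{Bk}\le r<s$, and let $m'$ be the largest integer with $s(m')\le r$. By \eqref{slow}, we have $\sqrt m\le m'<m$, $r\le2s(m')$ and $m/m'\le LK^2$. Cut at $(U',m')$, where $U'$ is the middle third of $U$. The removed intervals contained in $U'$ cost at most
\[
e_{m'}k/m'\le Bk/s(m')^2\le4 .
\]
The others contain an endpoint of $U'$, so there are at most $2l$ of each length $l$. By the first bound in \eqref{cut}, they cost at most $L\gamma\log(m/m')$. Now condition on the increments outside $U'$ and apply \eqref{ess} with memory $m'$. With \eqref{slow} this yields
\[
Q(|X_U-x|\le r)\le L(m/m')^{L\gamma}\big(r^2/(k\delta(m'))\big)^{d/2}\le LK^{L\gamma-d/2}\le LK^{-(d-1)/2}.
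\]

We have shown in particular that every ball of radius $\sqrt{Bk}$ has probability at most $L(B/\delta)^{(d-1)/2}$. This gives \eqref{ballB} for $\sqrt k\le r\le\sqrt{Bk}$. By \eqref{mean} with $t=k$, it also bounds the density of $X_U$ by $Lk^{-d/2}(B/\delta)^{(d-1)/2}$. This gives \eqref{ballB} for $r\le\sqrt k$.

\emph{The constant $B$ equals $1$ for large $m$.} If $B\le\delta$, then \eqref{ballB} and \eqref{ballv} give $e_m\le LB^2/\delta^2$. So in all cases
\[
e_m\le L\min(\gamma,B^2/\delta^2)\le L\sqrt\gamma\,B/\delta\le B/(2\delta).
\]
By induction $e_m\delta(m)$ is bounded, and its upper limit $b$ satisfies $b\le\max(1,b)/2$. Thus $B=1$ for large $m$, and \eqref{ballv} completes the proof.
\end{proof}

\subsection{The flow of the diffusion constant}

The strength of the interaction on scale $\tau$ is measured by
\[
g(\tau)=\tau^2\,\vb\big(\tau\delta(\tau)\big).
\]
Clearly $g\le\bar\lambda/\delta^2$ for large $\tau$. Also $g\le L\gamma$ by Lemma \ref{LeKey} and \eqref{reg}, because $\Pi_\tau(|X_T|\le Ls(\tau))\ge1/2$.

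We call a measure \emph{$k$-regular} in two cases. The first is $\Pi_\tau$ with $T=k$, where we put $W=\Z$. The second is a $w$-measure on $W$ with free boundary condition, such that $w_J=1$ for $|J|<k$, and $w_J=0$ whenever $|J|>k$ and $0,1\in J$.

\begin{lemma}\label{LeLoc}
Let $k$ be large and let $Q$ be $k$-regular.
\begin{enumerate}
\item[a)] If $J\subset[-k,k]$ has length $k$, then $\|v(X_J)\|_q\le L\vb(k\delta(k))$.
\item[b)] Given $N$ and $\varepsilon$, there is $g_0=g_0(N,\varepsilon,d,\bar\lambda)>0$ with the following property. Suppose that $k$ is large enough, $g(k)\le g_0$, and $W\supset U:=[-(N+1)k,(N+1)k]$. If $J_1,\dots,J_r\subset[-Nk,Nk]$ are disjoint and of length $k$, then the law of $(X_{J_i}/s(k))_{i\le r}$ is within Prokhorov distance $\varepsilon$ of that of independent copies of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\lfloor k/M\rfloor$ with $M\ge2$, and let $\Lambda\ge1$. For each $l>k$, at most $2\Lambda k+1$ intervals of length $l$ and positive weight meet $[-\Lambda k,\Lambda k]$. If $J\subset[-\Lambda k,\Lambda k]$ and $|J|\ge m$, Lemma \ref{LeDom} therefore bounds the cost of the cut at $(J,m)$ by $L(\Lambda,M)$. Proposition \ref{PrBall}, \eqref{reg} and \eqref{slow} give
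\begin{equation}\label{locv}
\|v(X_J)\|_q\le L(\Lambda,M)\,g(k)k^{-2}.
\end{equation}
This proves a). The bound \eqref{locv} remains valid if some intervals longer than $m$ have already been removed. By a), \eqref{three} and \eqref{der},
\begin{equation}\label{derg}
|\delta'(\tau)|\le Lg(\tau)\delta(\tau)/\tau .
\end{equation}

For b), take $M\ge9$ and $\Lambda\ge2N+2$, and cut at $(U,m)$. We use \eqref{locv} for the removed intervals inside $[-\Lambda k,\Lambda k]$, and Lemma \ref{LeDom} for the others. The cost is at most $L(\Lambda,M)g(k)+LN/\Lambda$. By \eqref{mix}, the total variation distance between $Q$ and $\Pi_m$ on $[-Nk,Nk]$ is at most this cost plus $Le^{-cM}$. By \eqref{derg}, $|\delta(m)/\delta(k)-1|\le L(M)g(k)$. Now use (CLT), choosing first $M$ and $\Lambda$ large and then $g_0$ small.
\end{proof}

\begin{proposition}\label{PrFlow}
If $\mathcal V(\infty)<\infty$, then $\delta(\tau)$ has a finite limit. Otherwise, with $\mathcal F(t)=\int_1^tyF(y)\,dy$,
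\[
\delta(\tau)^2\sim\frac8d\,\mathcal F\big(\tau\delta(\tau)\big)\sim\frac{16\,\mathcal V(\tau)}{d(d-2)(d-4)} .
\]
\end{proposition}

\begin{proof}
Substitute $r=\sqrt y\,|G|$. Using \eqref{reg}, the bound on $r^4v(r)$ at infinity, and $E|G|^{-4}=1/((d-2)(d-4))$, we find
\begin{equation}\label{FV}
\mathcal F(t)=2E\Big[|G|^{-4}\int_{|G|}^{\sqrt t|G|}r^3v(r)\,dr\Big]=\frac{2\,\mathcal V(t)}{(d-2)(d-4)}+O(1).
\end{equation}
We take $t=\tau\delta(\tau)$ as the variable. By \eqref{derg}, $dt/d\tau=\delta(1+O(g))$ and $|d\delta^2/dt|\le LtF(t)$. This proves the first claim.

For the second claim we evaluate \eqref{der}. By \eqref{three}, the terms with $\max(|a|,|b|)>N$ contribute at most $Le^{-cN}tF(t)$. In the other terms, divide $Y_a$ by $\sqrt t$ and $v$ by $\vb(t)$. By \eqref{reg}, the rescaled potentials are uniformly bounded and uniformly Lipschitz outside any ball around $0$. The products are uniformly integrable by Lemmas \ref{LeMom} and \ref{LeLoc}~a), since $1/q+1/(2d)<1$.

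Hence, given $\varepsilon>0$ and provided $g(\tau)$ is small enough, Lemma \ref{LeLoc}~b) lets us replace the $Y_a$ by independent vectors of density $\phi_t$, with a total error of at most $\varepsilon tF(t)$. After this replacement only the term $a=b=0$ is nonzero. It equals $2t^2F'(t)$, because $2t^2\partial_t\phi_t=(|x|^2-dt)\phi_t$. Thus
\[
\frac{d\delta^2}{dt}=-\frac4d\,t^2F'(t)+O\big((\varepsilon+g)\,tF(t)\big).
\]
We integrate by parts. The boundary term $t^2F(t)$ is bounded, so the main term contributes $\frac8d\mathcal F(t)+O(1)$.

Since $g\le L\gamma$, we may first take $\varepsilon$ to be a small constant. This shows that $\delta\to\infty$. Hence $g\to0$, so that $\varepsilon$ can be taken arbitrarily small, which gives the first equivalence. The second follows from \eqref{FV} and $\mathcal V(\tau\delta)-\mathcal V(\tau)=O(\log\delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThMain}}

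We take $\delta_n=\delta(n)$ for large $n$. The statements on $\delta_n$ in c) and d) are then Proposition \ref{PrFlow}.

\subsubsection{Moments}

We show that under $P_n$, for every interval $I\subset[1,n]$ of length $k$,
\begin{equation}\label{kolm}
\|X_I\|_{4d}\le L(k/n)^{1/3}s(n).
\end{equation}
First remove all intervals containing a given site $i$. Those of length at most $\log^3n$ cost $O(\log\log n)$, by Lemma \ref{LeDom}. The longer ones cost at most $L\gamma\log n$, by Lemma \ref{LeKey} applied to the larger of their two parts on either side of $i$. After the removal $\xi_i$ is standard normal. So $\|\xi_i\|_{4d}\le n^{L\gamma}$ under $P_n$, which gives \eqref{kolm} for $k\le n^{1/10}$.

Next let $k>n^{1/10}$, and suppose that $I$ is at distance at least $k$ from both ends of $[1,n]$. Let $m=\lfloor k/20\rfloor$, let $U$ be the $9m$-neighborhood of $I$, and cut at $(U,m)$. By \eqref{cut}, \eqref{mix} and \eqref{mom},
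\[
\|X_I\|_{4d}\le L(n/k)^{L\gamma}\sqrt{k\delta(m)},
\]
and \eqref{kolm} follows from \eqref{slow}. A general $I$ is a disjoint union of intervals of these two kinds, whose lengths decrease geometrically towards the ends of $[1,n]$. Summing proves \eqref{kolm}.

\subsubsection{Proof of a) and b)}

Let $P_n^m$ be the $m$-measure on $[1,n]$ with free boundary condition, and let $p_n^m$ be its endpoint density. By Proposition \ref{PrBall}, the cost of passing from $P_n$ to $P^m_n$ is at most
\[
Ln\sum_{l>m}\vb(l\delta(m))\le\frac{Ln}{m\,\delta(m)^2}\,\sup_{t\ge m}t^2\vb(t).
\]
If $\mathcal V(\infty)<\infty$, the supremum tends to $0$, and we let $n/m\to\infty$ sufficiently slowly. Otherwise we take $m=\lfloor n\delta_n^{-3/2}\rfloor$. In both cases
\[
P_n\le(1+o(1))P_n^m,\qquad\delta(m)\sim\delta_n,\qquad\varepsilon_n:=s(m)^2/n\to0 .
\]
By \eqref{mix}, $P^m_n$ and $\Pi_m$ are asymptotically equal in total variation on $[\sqrt{nm},\,n-\sqrt{nm}]$. The two end pieces are negligible by \eqref{kolm}. So (CLT) gives convergence of the finite-dimensional distributions under both $P_n$ and $P_n^m$. Tightness and convergence of the second moment follow from \eqref{kolm}. This proves b).

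For a), put $t=n\sqrt{\varepsilon_n}$. Since $t/n\to0$, inequality \eqref{mean} gives
\[
p_n\le(1+o(1))\,p_n^m*\phi_t .
\]
We compute the right side by Fourier inversion. The region $|\theta|>c/s(m)$ contributes at most $Lt^{-d/2}e^{-c/\sqrt{\varepsilon_n}}$, which is $o(s(n)^{-d})$ for both choices of $m$. In the complementary region we rescale by $s(n)$ and use b), \eqref{four} and dominated convergence. We obtain
\[
\|p_n^m*\phi_t-\phi_{n\delta_n}\|_\infty=o(s(n)^{-d}),
\]
which gives the pointwise bound in a). Together with tightness, this bound implies $\int(p_n-\phi_{n\delta_n})_+\to0$. As both functions are probability densities, a) follows.

\subsubsection{The partition function}

By Jensen's inequality $Z_n\ge\exp(-n\sum_kF(k))$, so $\mu>0$. Put $b_n=\log(Z_n^2/Z_{2n})\ge0$. Then
\begin{equation}\label{dyad}
\log(Z_n\mu^{-n})=\sum_{i\ge0}2^{-i-1}b_{2^in}.
\end{equation}
Realize $Z_{2n}$ on $W=[-n+1,n]$, and call an interval \emph{crossing} if it contains both $0$ and $1$. Removing all crossing intervals turns $Z_{2n}$ into $Z_n^2$.

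Suppose $\mathcal V(\infty)<\infty$, so that $\sum_kkF(k)<\infty$. By \eqref{remove} and Lemma \ref{LeDom}, $b_n$ is bounded, and the crossing intervals longer than $l$ contribute at most $\sum_{k>l}kF(k)$ to it. By time reversal, $b_n$ therefore converges if, for each $l$, the law of the first $l$ increments under $P_n$ converges in total variation.

To check this, cut at $([1,Nm],m)$ with $m\ge l$. The cost is at most $Nm\sum_{k>m}F(k)$, which tends to $0$ as $m\to\infty$ for fixed $N$. After the cut, the proof of Proposition \ref{PrMix} shows that the increments beyond $Nm$ influence the law on $[1,m]$ by at most $Le^{-cN}$. So these laws form a Cauchy sequence, and \eqref{dyad} gives c).

Suppose $\mathcal V(\infty)=\infty$. We switch on the crossing intervals in order of increasing length. Let $Q_{k,\sigma}$ be the measure at the stage where those of length $k$ have weight $\sigma$. It is $k$-regular, and
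\[
b_n=\sum_k\int_0^1\sum_{J\text{ crossing},\,|J|=k}Q_{k,\sigma}[v(X_J)]\,d\sigma .
\]
By Lemma \ref{LeDom}, the terms with $k>n/3$, and those with bounded $k$, contribute $O(1)$. Since $g\to0$, Lemma \ref{LeLoc} gives $Q_{k,\sigma}[v(X_J)]\sim F(k\delta(k))$ as $k\to\infty$, uniformly in $\sigma$, $J$ and $n\ge3k$. With $t=k\delta(k)$ and Proposition \ref{PrFlow},
\[
b_n\sim\sum_{k\le n}kF(k\delta(k))\sim\int^{n\delta_n}\frac{d\mathcal F(t)}{\frac8d\mathcal F(t)}\sim\frac d4\log\delta_n .
\]
By \eqref{slow}, $\log\delta_{2^in}=\log\delta_n+O(i)$. So \eqref{dyad} gives d). \qed

\section{Arbitrary coupling in the marginal case: Proof of Lemma \ref{LeKey}}\label{SecKey}

Assume V2. Lemma \ref{LeDom} gives the desired bound with a constant of order $\lambda$ in place of $\gamma$. To do better, we have to show that the repulsion spreads the walk over distances much larger than the Gaussian ones.

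We first find a scale on which typical blocks of the walk are swollen. We then rotate all these blocks towards a common direction. The cost of the rotation is controlled by the interaction between the blocks, and it turns out to be small compared with the displacement produced.

Let $Q,I$ be as in the lemma, and put $n=|I|$. It suffices to consider a fixed boundary condition. In this section constants may also depend on $a$. All integrations by parts below are legitimate even if $a=0$, because $e^{-H}$ vanishes to infinite order at the singularities of $H$.

\subsection{Choice of a scale}

Let $\partial_e$ be the derivative along the shift of all $\xi_i$, $i\in I$, by a unit vector $e$. Sums over $e$ run over an orthonormal basis. With $\mathcal U=H+\frac12\sum_{i\in W}|\xi_i|^2$, integration by parts gives $Q[\partial_e^2\mathcal U]=Q[(\partial_e\mathcal U)^2]\ge0$. Summing over $e$,
\[
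dn+\sum_Jw_J|J\cap I|^2\,Q[\Delta v(X_J)]\ge0 .
\]
Under V2 we have $-\Delta v\ge cv^{3/2}$. Define $x_j>0$ and $S_j$ by
\[
x_j^3=\frac1n\sum_{J\subset I,\ 2^j\le|J|<2^{j+1}}|J|^2\,Q[v(X_J)^{3/2}],\qquad S_j=1+\sum_{i=0}^jx_i^2 .
\]
Then $\sum_{j\le j_0}x_j^3\le L$ whenever $2^{j_0+1}\le k_0$.

For each $\varepsilon>0$ there is $j_0=j_0(\varepsilon)$ such that some $j\le j_0$ satisfies
\begin{equation}\label{scale}
x_jS_j\le\varepsilon .
\end{equation}
Indeed, suppose that this fails. Since $S_j\le LS_{j-1}$, where $S_{-1}=1$,
\[
L\ge\sum_{j\le j_0}x_j^3\ge\varepsilon\sum_{j\le j_0}\frac{S_j-S_{j-1}}{S_j}\ge c\varepsilon\log S_{j_0}.
\]
Then $x_j\ge\varepsilon e^{-L/\varepsilon}$ for all $j\le j_0$, which bounds $j_0$. We fix $j$ as in \eqref{scale}, and take $k_0$ large in terms of $j_0$.

Choose $k\in[2^j,2^{j+1})$ uniformly, and then a uniformly shifted partition of $\Z$ into intervals of length $k$. Those contained in $I$ are called \emph{blocks}. Their number $N$ is of order $n/k$. Let $Y_b$ be the sum of the increments in block $b$. Let $\mathcal E$ be the sum of $w_JQ[v(X_J)]$ over all $J$ that meet a block without being contained in one. We claim that on average over this choice, and hence for some choice,
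\begin{equation}\label{blocks}
\sum_bQ[v(Y_b)^{3/2}]\le LNk^{-3}x_j^3,\qquad\mathcal E\le LNS_j .
\end{equation}
The first bound follows directly from the definition of $x_j$. For the second we distinguish three kinds of intervals.
\begin{itemize}
\item Given $k$, an interval $J\subset I$ with $|J|<2^{j+1}$ contributes with probability at most $|J|/k$. By H\"older's inequality,
\[
\sum_{J\subset I,\ 2^i\le|J|<2^{i+1}}|J|\,Q[v(X_J)]\le Lnx_i^2 .
\]
So these intervals contribute at most $LNS_j$ on average.
\item There are at most $Lk^2$ intervals with $|J|<2^{j+1}$ that meet both $I$ and $I^c$. By Lemma \ref{LeDom} they contribute at most $Lk^2\le LN$.
\item For the longer intervals that meet $I$, assumption ii) and Lemma \ref{LeDom} give $w_JQ[v(X_J)]\le L|J|^{-2}$. They contribute at most $L(n/k+\log\ell)\le LN$, because $\log\ell\le\sqrt n$.
\end{itemize}

\subsection{The cost of turning the blocks}

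Condition on the increments outside the blocks, and on the increments of each block up to a rotation of that block. What remains is an element of $SO(d)^N$, with density proportional to $e^{-H}$ with respect to Haar measure. Put $\hat Y_b=Y_b/|Y_b|$, and define a smooth vector field $\Psi_e$ on this group by
\[
\Psi_e\xi_i=\Omega_{b,e}\,\xi_i\quad(i\in b),\qquad\Omega_{b,e}=e\hat Y_b^T-\hat Y_be^T .
\]
Then $\Psi_eY_b=|Y_b|\pi_be$, where $\pi_b$ is the orthogonal projection onto $Y_b^\perp$. The divergence $D_e$ of $\Psi_e$ is a sum over $b$ of a fixed smooth function of $\hat Y_b$ and $e$. Therefore $|\Psi_eD_e|\le LN$. Integration by parts gives
\begin{equation}\label{ibp}
Q[\Psi_ef]=Q\big[f\,(\Psi_eH-D_e)\big].
\end{equation}

\begin{lemma}\label{LeRot}
$\sum_eQ[(\Psi_eH-D_e)^2]\le L(N+\mathcal E)$.
\end{lemma}

\begin{proof}
By \eqref{ibp} with $f=\Psi_eH-D_e$, the left side is at most $LN+\sum_eQ[\Psi_e^2H]$. Let $\Delta_b$ be the sum of the squares of the standard generators $e_ie_j^T-e_je_i^T$, $i<j$, acting on block $b$. Each generator $\mathcal L$ satisfies $Q[\mathcal L^2H]=Q[(\mathcal LH)^2]$, so $Q[\Delta_bH]\ge0$.

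The term $v(X_J)$ is constant on the group if $J$ is contained in a block or meets no block. So it is enough to find a constant $L_2$ such that, pointwise and for all other $J$,
\begin{equation}\label{point}
\Big(\sum_e\Psi_e^2+L_2\sum_b\Delta_b\Big)v(X_J)\le Lv(X_J).
\end{equation}

Put $r^2=a^2+|X_J|^2$ and $y=X_J/r$, so that $|y|\le1$. At the point $X_J$ we have
\[
\nabla^2v=4\lambda r^{-6}(6yy^T-\mathrm{Id}),\qquad|\nabla v|\le4\lambda r^{-5}.
\]
Let $z_b=X_{J\cap b}$. Let $R$ be the sum of $|z_b|$ over the blocks contained in $J$, and let $R'$ be the sum over the other blocks that meet $J$, of which there are at most two. Then $|\Psi_e^2X_J|\le L(R+R')$, and $\Psi_eX_J=(A+A')e$ with
\[
A=\sum_{b\subset J}|Y_b|\pi_b,\qquad\|A'\|\le LR' .
\]
The symmetric matrix $A$ has norm at most $R$ and trace $(d-1)R$. Since $d\ge8$,
\[
6|Ay|^2-\operatorname{tr}A^2\le\Big(6-\frac{(d-1)^2}d\Big)R^2\le-\frac{R^2}8 .
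\]
Absorbing the mixed terms in $A$ and $A'$, we obtain
\[
\sum_e\Psi_e^2v(X_J)\le4\lambda r^{-6}\Big(-\frac{R^2}{16}+LR'^2\Big)+Lr^{-5}(R+R').
\]
On the other hand,
\begin{align*}
\Delta_bv(X_J)&=\operatorname{tr}\big[(|z_b|^2\mathrm{Id}-z_bz_b^T)\nabla^2v\big]-(d-1)z_b\cdot\nabla v\\
&\le-4\lambda(d-7)r^{-6}|z_b|^2+Lr^{-5}|z_b| .
\end{align*}
For large $L_2$, the left side of \eqref{point} is therefore at most
\[
-cr^{-6}(R+R')^2+Lr^{-5}(R+R')\le Lr^{-4}.
\]
This proves \eqref{point}.
\end{proof}

\subsection{End of the proof}

Let $J\supset I$ with $X_J$ finite, let $\rho>0$, and put $\Sigma=\sum_b|Y_b|$. The map $\varphi(y)=y/\sqrt{1+|y|^2}$ is bounded by $1$. Its Jacobian is positive definite, and is at least $\frac13\mathrm{Id}$ on the unit ball. For $f_e=e\cdot\varphi(X_J/\rho)$ we thus have
\[
\sum_e\Psi_ef_e=\frac1\rho\sum_b|Y_b|\operatorname{tr}\big[\nabla\varphi(X_J/\rho)\,\pi_b\big]\ge\frac{\Sigma}{\rho}\,1_{\{|X_J|\le\rho\}} .
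\]
By \eqref{ibp}, the Cauchy--Schwarz inequality, Lemma \ref{LeRot} and \eqref{blocks},
\begin{equation}\label{sig}
Q\big[\Sigma\,1_{\{|X_J|\le\rho\}}\big]\le L\rho\sqrt{NS_j}.
\end{equation}

Let $\eta>0$. By \eqref{blocks} and Markov's inequality, with probability at least $1-\eta$,
\[
\frac1N\sum_b(a+|Y_b|)^{-6}\le\frac{Lx_j^3}{\eta k^3}.
\]
On this event Jensen's inequality gives $a+\Sigma/N\ge c\eta^{1/6}\sqrt{k/x_j}$. Since $x_j\le\varepsilon$, the term $a$ can be absorbed if $\varepsilon$ is small in terms of $\eta$. Now take $\rho=K\sqrt n$. From \eqref{sig} and \eqref{scale},
\[
Q\big(|X_J|\le K\sqrt n\big)\le\eta+LK\eta^{-1/6}\sqrt{x_jS_j}\le\eta+LK\eta^{-1/6}\sqrt\varepsilon\le2\eta ,
\]
provided $\varepsilon$ is small in terms of $K$ and $\eta$.

Finally, $q<3/2$, and $\|v(X_J)\|_{3/2}\le Ln^{-2}$ by Lemma \ref{LeDom}, since $d>6$. H\"older's inequality gives
\[
\|v(X_J)\|_q\le L\big(K^{-4}+\eta^{1/q-2/3}\big)n^{-2}.
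\]
Choose $K$ large and $\eta$ small so that the right side is at most $\gamma n^{-2}$. Then choose $\varepsilon$, $j_0$ and $k_0$, in this order. This proves Lemma \ref{LeKey}. \qed

\end{document}
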